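\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}

\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Newton strata in Cartan double cosets]{Flatness over the adjoint
quotient and Newton strata in Cartan double cosets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
Kottwitz \cite{kottwitz06} defined Newton strata in the adjoint quotient of
a split reductive group with simply connected derived group, and found that
their codimensions are the numbers predicted by Chai \cite{chai00} for
Shimura varieties. We will show that his formula remains valid in each Cartan
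double coset of the group itself, and that this has a geometric cause: the
map to the adjoint quotient is faithfully flat modulo every power of the
uniformizer (Theorem \ref{thm.flat}). Codimensions and closures can therefore
be computed in the adjoint quotient, for Newton strata and for any other
condition involving finitely many digits of the invariants.

The theorem holds for every connected reductive group, wildly ramified ones
included, for every special parahoric subgroup, and for twisted as well as
ordinary conjugation. The field may have equal or mixed characteristic, and
the residue characteristic is arbitrary. The proof is elementary. It pulls
the map back to a product of Steinberg cross-sections, where it degenerates
to a monomial map. Earlier work is discussed in \ref{sub.compare}.

\subsection{Truncations of schemes over $\mathcal O$}
Throughout, $F$ is a complete discretely valued field with valuation ring
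$\mathcal O$, uniformizer $\pi$, algebraically closed residue field $k$ and
absolute Galois group $\Gamma$. In equal characteristic we fix a coefficient
field $k\subset\mathcal O$. We denote by $v$ the valuation on $\bar F$ with
$v(\pi)=1$, and put $\val=-v$, which is the sign used in \cite{kottwitz06}.

For an $\mathcal O$-scheme $Y$ of finite type, $Y_n$ denotes Greenberg's
$k$-scheme \cite{greenberg61}, whose $k$-points are $Y(\mathcal O/\pi^n)$.
If $Y$ comes from $k\subset \mathcal O$, this is the scheme of
$(n-1)$-jets. Suppose that $Y$ is smooth. Then $Y_n$ is smooth of dimension
$n\dim Y_F$. A \emph{cylinder} in $Y(\mathcal O)$ is the inverse image of a
constructible subset of some $Y_n$. Its closure, irreducible components and
codimension are computed in $Y_n$, and do not depend on $n$.

\subsection{The example of $GL_N$}
Let $K=GL_N(\mathcal O)$ and $z=\diag(\pi^{-\mu_1},\dots,\pi^{-\mu_N})$ with
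$\mu_1\ge\dots\ge\mu_N$. For $g\in KzK$ the elements
\[
c_i(g)=\pi^{\mu_1+\dots+\mu_i}\tr(\wedge^ig)
\]
lie in $\mathcal O$. Given a Newton polygon $\nu\le\mu$, the Newton polygon of
$g$ is bounded by $\nu$ exactly when, for each $i<N$, the first
$\lceil\sum_{j\le i}(\mu_j-\nu_j)\rceil$ of the $\pi$-adic digits of $c_i(g)$
vanish. On the adjoint quotient these digits are coordinates, and Kottwitz's
formula counts them. On $KzK$ they are complicated functions, and the question
is whether they are independent.

The method can be seen when $N=2$. Every element of $SL_2(\mathcal O)$ is a
product of matrices
$\epsilon(t)=\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$, and
\[
c_1\bigl(z\epsilon(t_1)\cdots\epsilon(t_m)\bigr)
=t_1\cdots t_m+\text{terms of lower degree}.
\]
The condition $\pi^n\mid t_1\cdots t_m$ defines a finite union of linear
spaces of codimension $n$. We will see that the lower terms cannot decrease
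this codimension.

\subsection{Group theoretic preliminaries}
Let $G$ be a connected reductive group over $F$. It is quasi-split, since $k$
is algebraically closed. Choose a maximal split torus $S$, with centralizer
$T$, and a Borel subgroup $B\supset T$ over $F$. Let $x$ be a special vertex in
the apartment of $S$, and let $K\subset G(F)$ be its parahoric subgroup.
Finally, let $\theta$ be an $F$-automorphism of $G$ that preserves $T$, $B$ and
$x$ and satisfies $\theta^d=1$. The reader may wish to take $\theta=1$ and
$d=1$.

Put $\mathfrak a=X_*(T)\otimes\mathbb R$. Let $\Delta$ be the set of simple
roots of $T$ over $\bar F$. We regard the fundamental weights $\varpi_\alpha$
$(\alpha\in\Delta)$ as linear forms on $\mathfrak a$ vanishing on its central
part, and write $\nu\le\nu'$ when $\nu'-\nu$ is a non-negative combination of
simple coroots. The actions of $\Gamma$ and $\theta$ commute and preserve
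$\Delta$. An element of $\mathfrak a$ fixed by both is called
\emph{invariant}. Let $\Delta_1,\dots,\Delta_l$ be the orbits in $\Delta$ of the
group they generate, choose $\alpha_i\in\Delta_i$, and put
\[
\omega_i=\sum_{\alpha\in\Delta_i}\varpi_\alpha .
\]

For $t\in T(\bar F)$ define $\nu_t\in\mathfrak a$ by
$\langle\chi,\nu_t\rangle=\val\chi(t)$ for $\chi\in X^*(T)$. Given $g\in G(F)$,
take $t$ conjugate to the semisimple part of
$g\theta(g)\cdots\theta^{d-1}(g)$. The \emph{Newton point} $\nu(g)$ is the
dominant element in the Weyl group orbit of $\nu_t/d$. It is invariant, and
is unchanged when $g$ is replaced by $hg\theta(h)^{-1}$.

Every $K$-double coset contains an element $z\in T(F)$ for which $\mu:=\nu_z$
is dominant. We fix such a $z$, and write $\bar\mu$ for the average of $\mu$
under $\theta$. Let $\mathcal N_\mu$ be the set of dominant invariant
$\nu\le\bar\mu$ such that $\langle\omega_i,\mu-\nu\rangle\in\mathbb Z$ whenever
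$\langle\alpha_i,\nu\rangle>0$.

\subsection{The map $c$}
Let $G'$ be the simply connected cover of the derived group of $G$. We write
$T'$ and $K'$ for the analogs of $T$ and $K$, and $\mathcal G$ for the smooth
parahoric group scheme with $\mathcal G(\mathcal O)=K'$. Both $T$ and $\theta$ act
on $G'$.

Let $\Omega_i$ be the $\theta$-orbit of $\alpha_i$. Let $F_i$ be its field of
definition, with valuation ring $\mathcal O_i$, degree $e_i=[F_i:F]$ and
normalized valuation $v_i=e_iv$. Put
$\lambda_i=\sum_{\alpha\in\Omega_i}\varpi_\alpha$, so that $\omega_i$ agrees with
$e_i\lambda_i$ on $\Gamma$-fixed vectors. Let $V_i$ be the Weyl module for $G'$
with highest weight $\lambda_i$. There is a unique way to let $T$ and $\theta$
act on $V_i$, compatibly with their actions on $G'$, so that they fix the
highest weight vector. In particular $z$ acts on the $\xi$-weight space by
$(\xi-\lambda_i)(z)$. The function
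\[
c_i(g)=\tr(zg\theta\,;V_i)\qquad(g\in G')
\]
is defined over $F_i$, and we will check in \ref{sub.int} that the $c_i$ give a
morphism of $\mathcal O$-schemes
\[
c:\mathcal G\longrightarrow
\mathbb A:=\prod_{i=1}^l\Res_{\mathcal O_i/\mathcal O}\mathbb A^1 .
\]

When $G$ is split and simply connected and $\theta=1$, the $c_i$ are rescaled
fundamental characters. They identify $\mathbb A(\mathcal O)$ with the subset
$\mathbb A(F)_{\le\mu}$ of the adjoint quotient studied in \cite{kottwitz06},
and $c(g)$ is then the image of $zg$ in that quotient.

\subsection{Newton strata in $\mathbb A(\mathcal O)$}
For $\nu\in\mathcal N_\mu$, let $\mathbb A_{\le\nu}$ be the set of
$a\in\mathbb A(\mathcal O)=\prod\mathcal O_i$ such that
\begin{equation}\label{eq.ineq}
v_i(a_i)\ge\langle\omega_i,\mu-\nu\rangle\qquad(i=1,\dots,l).
\end{equation}
Let $\mathbb A_\nu$ be the subset on which equality holds for all $i$ with
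$\langle\alpha_i,\nu\rangle>0$. The following extension of
\cite[Theorem 1.5.2]{kottwitz06} is obtained by Kottwitz's own argument, in
section \ref{sec.prop}.

\begin{proposition}\label{prop.base}\hfill
\begin{enumerate}
\item $\mathbb A(\mathcal O)$ is the disjoint union of the sets $\mathbb A_\nu$
$(\nu\in\mathcal N_\mu)$.
\item $\mathbb A_\nu$ is a non-empty irreducible cylinder of codimension
\begin{equation}\label{eq.codim}
\sum_{i=1}^l\lceil\langle\omega_i,\mu-\nu\rangle\rceil .
\end{equation}
Its closure is $\mathbb A_{\le\nu}$, which is the union of the
$\mathbb A_{\nu'}$ with $\nu'\le\nu$.
\item For $g\in K'$ we have $\nu(zg)\in\mathcal N_\mu$ and
$c(g)\in\mathbb A_{\nu(zg)}$.
\end{enumerate}
\end{proposition}

\subsection{Flatness}
Our main result, proved in section \ref{sec.flat}, is the following.

\begin{theorem}\label{thm.flat}
For every $n\ge1$ the morphism $c_n:\mathcal G_n\to\mathbb A_n$ is faithfully
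flat.
\end{theorem}

A flat morphism of varieties is open, preserves codimension, and pulls regular
sequences back to regular sequences. This gives the next statement.

\begin{corollary}\label{cor.cyl}
Let $Z\subset\mathbb A(\mathcal O)$ be a non-empty cylinder. Then $c^{-1}(Z)$ is
non-empty, and its closure is $c^{-1}(\bar Z)$. If $Z$ has pure codimension,
then $c^{-1}(Z)$ has the same pure codimension. The scheme-theoretic inverse
image in $\mathcal G_n$ of a smooth subvariety of $\mathbb A_n$, such as a closed
Newton stratum, is a local complete intersection.
\end{corollary}

The case $\mu=0$ already says something about small residue characteristics.
For example, all jet schemes of the unipotent variety of a split simply
connected group are complete intersections in the jet schemes of the group. We
also obtain the following (see \ref{sub.gl}).

\begin{corollary}\label{cor.gl}
The characteristic polynomial $\mathfrak{gl}_N\to\mathbb A^N$ is flat after
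truncation at any level. In particular, over any field, the scheme of $m$-jets
of the nilpotent cone of $\mathfrak{gl}_N$ is a complete intersection of
dimension $(m+1)(N^2-N)$.
\end{corollary}

\subsection{Newton strata in $KzK$}
Put $X=KzK$, and let $K(n)$ be the $n$-th congruence subgroup of $K$. Then
$X/K(n)$ is a variety over $k$, homogeneous under $K\times K$. (In mixed
characteristic it is understood to be a perfect variety.) Thus we may speak of
cylinders in $X$. Put
\[
X_\nu=\{g\in X:\nu(g)=\nu\},\qquad X_{\le\nu}=\{g\in X:\nu(g)\le\nu\}.
\]

\begin{theorem}\label{thm.strata}\hfill
\begin{enumerate}
\item $X_\nu$ is non-empty if and only if $\nu\in\mathcal N_\mu$.
\item For $\nu\in\mathcal N_\mu$, the set $X_\nu$ is a locally closed cylinder
with closure $X_{\le\nu}$.
\item Every irreducible component of $X_\nu$ has codimension \eqref{eq.codim}
in $X$.
\item Suppose that $G=G'$, and map $X$ to $\mathbb A(\mathcal O)$ by the functions
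$\lambda_i(z)^{-1}\tr(g\theta;V_i)$. The assertions of Corollary \ref{cor.cyl}
about non-emptiness, closure and codimension hold for this map and for every
cylinder $Z$.
\end{enumerate}
\end{theorem}

The proof is in \ref{sub.strata}.

\subsection{Comparison with earlier work}\label{sub.compare}
When $G$ is split and $\theta$ is a diagram automorphism, \eqref{eq.codim} is
Chai's formula for the unramified group whose Frobenius acts as $\theta$, in the
form given by Hamacher \cite{hamacher15}. For conjugation twisted by Frobenius,
the analog of parts (1)--(3) of Theorem \ref{thm.strata} was proved for split
groups by Viehmann \cite{viehmann13}, using purity and the dimensions of affine
Deligne--Lusztig varieties. Nie \cite{nie23} found the same numbers in a loop
version of Steinberg's cross-section. Newton strata for general twists are
constructed as schemes in \cite{hhz26}.

The fibers of $c$ over regular semisimple points are closely related to
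Kottwitz--Viehmann varieties. The dimensions of these were found by Bouthier,
Chi and He (see \cite{chi22,he25}) under restrictions on the residue
characteristic; \cite{he25} assumes that it does not divide the order of the
Weyl group. The reduction method used in \cite{he25} should also allow the
number \eqref{eq.codim} to be carried over from the Frobenius case. The new
point here is Theorem \ref{thm.flat}, which applies to all cylinders and uses
none of these results.

The flatness theorems closest to ours concern split Lie algebras, and
correspond to $\mu=0$ and $\theta=1$. In characteristic zero there is the theorem
of Eisenbud and Frenkel in the appendix to \cite{mustata01}. For residue
characteristic greater than twice the Coxeter number, flatness is due to
Bouthier, Kazhdan and Varshavsky \cite{bkv22} in equal characteristic and to
Nissan and Varshavsky \cite{nv26} in mixed characteristic. For
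$\mathfrak{gl}_N$ in arbitrary characteristic, Aizenbud, Gourevitch, Kazhdan and
Sayag \cite{agks26} bound the dimensions in Corollary \ref{cor.gl} up to an
additive constant, and note that the exact value was not known in small
characteristic.

Several ingredients of our proof come from elsewhere. For a single
cross-section, the calculation of traces in \ref{sub.trace} goes back to
Steinberg \cite{steinberg65}, and to Mohrdieck \cite{mohrdieck03} in the twisted
case. Squarefree leading terms in Bott--Samelson coordinates were exploited by
Knutson \cite{knutson09}, and Thomsen \cite{thomsen06} built Frobenius
splittings from the fundamental characters. The filtration in \ref{sub.filt} is
the one given by a Gauss norm. It plays the role that Bando's degeneration from
mixed to equal characteristic plays in \cite{nv26}.

\subsection{Can the hypotheses be weakened?}
First, when the derived group is not simply connected, the passage to $G'$
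cannot be avoided (compare \cite[1.11]{kottwitz06}). The adjoint quotient of
$PGL_2$ is the line with coordinate $\tr^2/\det$. The inverse image of
$\pi^2\mathcal O$ in $PGL_2(\mathcal O)$ has codimension $1$, so flatness fails at
level $2$.

Second, $K$ cannot be replaced by an arbitrary parahoric subgroup. Take
$G=SL_3$, with Iwahori subgroup $I$, affine simple reflections $s_0,s_1,s_2$,
and $w_0=s_1s_2s_1$. An element of $Is_0w_0s_0I$ can be written as $hgh'$ with
$h,h'\in Is_0I$ and $g\in Iw_0I$, and it is conjugate to $gh'h$. If $h'h\in I$,
which is a condition of codimension $1$, its Newton point is $0$. Otherwise
$gh'h\in Iw_0s_0I$, and its Newton point is $(1,0,-1)$, because $w_0s_0$ is a
translation by a coroot. Formula \eqref{eq.codim} would give codimension $2$. We
do not determine which Iwahori double cosets are flat over their closed Newton
stratum in the adjoint quotient.

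\section{Proof of Proposition \ref{prop.base}}\label{sec.prop}
\subsection{Integral structures}\label{sub.int}
Choose a finite Galois extension $E/F$ that splits $T$ and over which $x$
becomes hyperspecial; see \cite[4.2]{bt84} for the embedding of apartments. It
is totally ramified, say of degree $e$. The point $x$ determines a Chevalley
model of $G'$ over $\mathcal O_E$. The automorphism $\theta$ acts on this model,
and its group of $\mathcal O_E$-points contains $K'$.

Let $\Lambda_i\subset V_i$ be the Weyl module for the model. It is the direct sum
of its weight spaces, and is stable under $K'$ and $\theta$. It is also stable
under $z$, since for every weight $\xi$ of $V_i$
\[
v\bigl((\xi-\lambda_i)(z)\bigr)=\langle\lambda_i-\xi,\mu\rangle\ge0 .
\]
Hence $c_i(K')\subset\mathcal O_i$.

We will use several times the extension principle of \cite[1.7]{bt84}: if $Y$ is
smooth and $Y'$ is affine over $\mathcal O$, then an $F$-morphism carrying
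$Y(\mathcal O)$ into $Y'(\mathcal O)$ extends to a morphism $Y\to Y'$. In
particular $c$ extends to $\mathcal G\to\mathbb A$.

\subsection{Proof of parts (1) and (2)}
We recall \cite[Proposition 1.4.2]{kottwitz06}, which concerns only the root
system. Fix a central component in $\mathfrak a$, and let
$y_\alpha\in\mathbb R\cup\{-\infty\}$ be given for $\alpha\in\Delta$. There is a
unique dominant $r$ with that central component such that
$y_\alpha\le\langle\varpi_\alpha,r\rangle$ for all $\alpha$, with equality
whenever $\langle\alpha,r\rangle>0$. Moreover, a dominant $\nu$ with the same
central component satisfies $r\le\nu$ if and only if
$y_\alpha\le\langle\varpi_\alpha,\nu\rangle$ for all $\alpha$.

Given $a\in\mathbb A(\mathcal O)$, we apply this to the central component of
$\bar\mu$ and to
\[
y_\alpha=\bigl(\langle\omega_i,\mu\rangle-v_i(a_i)\bigr)/|\Delta_i|
\qquad(\alpha\in\Delta_i).
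\]
The resulting point $r(a)$ is invariant, by uniqueness. For invariant $\nu$, the
inequality $y_\alpha\le\langle\varpi_\alpha,\nu\rangle$ is the same as
\eqref{eq.ineq}. It follows that $r(a)\in\mathcal N_\mu$, that
$a\in\mathbb A_\nu$ if and only if $r(a)=\nu$, and that $a\in\mathbb A_{\le\nu}$ if
and only if $r(a)\le\nu$. This proves (1) and the last assertion of (2).

The rest of (2) is visible from the definitions: $\mathbb A_{\le\nu}$ is a
product of ideals of the stated colength, and $\mathbb A_\nu$ is a non-empty open
subset of it.

\subsection{Proof of part (3)}
Put $\nu=\nu(zg)$, which has the same central component as $\bar\mu$. Over
$\bar F$, write $z$ as a central element times the image of some
$z'\in T'(\bar F)$. Then $z$ acts on $V_i$ as $\lambda_i(z')^{-1}z'$. Taking
$d$-th powers, we see that the eigenvalues of $zg\theta$ on $V_i$ have valuations
\[
\langle\lambda_i,\mu\rangle-\langle\xi,\nu\rangle,
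\]
where $\xi$ runs through the weights of $V_i$ with their multiplicities.

The smallest valuation occurs for $\xi=\lambda_i$. Every other weight is obtained
from $\lambda_i-\alpha$, for some $\alpha\in\Omega_i$, by subtracting simple
roots. So when $\langle\alpha_i,\nu\rangle>0$ the smallest valuation occurs only
once. Therefore $v_i(c_i(g))\ge\langle\omega_i,\mu-\nu\rangle$, with equality when
$\langle\alpha_i,\nu\rangle>0$. This says that $r(c(g))=\nu$, and (3) follows.

\section{Proof of Theorem \ref{thm.flat}}\label{sec.flat}
We keep the field $E$ and the lattices $\Lambda_i$ of \ref{sub.int}. A
\emph{conjugate} of an element of $E$ always means a conjugate over $F$. We may
assume that $l\ge1$.

\subsection{The simple root groups}\label{sub.rank1}
Let $O_i$ be the $\Gamma$-orbit of $\alpha_i$, let $L_i\subset E$ be the field of
definition of $\alpha_i$, and put $f_i=[L_i:F]=|O_i|$. The set $\Omega_j\cap O_i$
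has $f_i/e_i$ elements if $j=i$, and is empty otherwise.

The roots in $O_i$ restrict to a single simple relative root $\bar\alpha_i$, and
$\bar\alpha_1,\dots,\bar\alpha_l$ represent the $\theta$-orbits of simple relative
roots. Let $U_i$ be the root group and $\sigma_i$ the reflection belonging to
$\bar\alpha_i$. Since $x$ is special, $\sigma_i$ has a representative
$\dot\sigma_i\in K'$.

With respect to a Chevalley--Steinberg system, $U_i$ has one of two descriptions
\cite[4.1--4.3]{bt84}.

\emph{Case I.} No two roots in $O_i$ are adjacent. An element $u\in U_i(F)$ is
given by a parameter $t\in L_i$. Over $E$ it is a product of root elements whose
parameters are the conjugates of $t$.

\emph{Case II.} The set $O_i$ consists of pairs of adjacent roots. Then $L_i$ has
an involution $s\mapsto\bar s$, with fixed field $L_i'$, and $u\in U_i(F)$ is given
by $(s,t)\in L_i^2$ with $t+\bar t=s\bar s$. Over $E$ it is a product of root
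elements. Up to sign, their parameters are conjugates of $s$ for the roots in
$O_i$, and conjugates of $t$ for the sums of adjacent pairs.

In both cases $U_i(F)\cap K'$ is defined by an inequality $v(t)\ge\delta$. Since
$x$ is special, $\delta=v(t_0)$ for some $t_0\in L_i$. To obtain the parameters for
the Chevalley model at $x$, one divides the conjugates of $t$ by elements of
valuation $\delta$, and the conjugates of $s$ by elements of valuation $\delta/2$.
We call the results the \emph{integral root coordinates} of $u$.

\begin{lemma}\label{lem.top}
The diagonal entry of $u\dot\sigma_i$ on the highest weight line of $V_j$ is a
fixed unit times a product of $|\Omega_j\cap O_i|$ conjugates of $t/t_0$.
\end{lemma}
\begin{proof}
This entry is multiplicative in the highest weight, so it suffices to consider a
fundamental weight $\varpi_\alpha$. If $\alpha\notin O_i$, the entry is a fixed
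unit. If $\alpha\in O_i$, the calculation takes place in $SL_2$ or $SL_3$. Up to a
fixed unit, the entry is then the upper right corner of $u$ or of $u^{-1}$ in the
integral model, and this is a unit multiple of a conjugate of $t/t_0$.
\end{proof}

\subsection{Products of cross-sections}
For $u=(u_1,\dots,u_l)$ with $u_i\in U_i(F)\cap K'$, put
\[
\epsilon(u)=u_1\dot\sigma_1\cdots u_l\dot\sigma_l\,\theta
\in K'\rtimes\mathbb Z/d\mathbb Z .
\]
Write $T_0'=T'(F)\cap K'$. We will use twice the following remark.
\begin{equation}\label{eq.remark}
\text{If $y$ is in the span of the relative roots and
$\theta y-y\in\textstyle\sum_i\mathbb R\bar\alpha_i$, then $\theta y=y$.}
\end{equation}
Indeed, the coefficients of $\theta y-y$ add up to zero along each $\theta$-orbit
of simple relative roots, and each orbit contains only one $\bar\alpha_i$.

\begin{lemma}\label{lem.gen}
For every $g\in K'$ we can write
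$g\theta=z_0\,\epsilon(u^{(1)})\cdots\epsilon(u^{(m)})$ with $z_0\in T_0'$, $m\ge1$
and $m\equiv1\pmod d$.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the set of all products of this form, with $m\ge1$ arbitrary.
It is closed under multiplication, since $\epsilon(u)T_0'$ consists of elements
$z_0\epsilon(u')$. A power of $w:=\epsilon(1)$ lies in $T_0'$, so $\mathcal M$
contains $T_0'$ and $w^{-1}$. Consider $\epsilon(u)w^{-1}$ when $u$ has only one
non-trivial entry. We see that $\mathcal M$ contains the intersection of $K'$ with
the root group of $\sigma_1\cdots\sigma_{i-1}\bar\alpha_i$, and hence with the root
group of every root in its $w$-orbit.

These orbits contain all non-divisible relative roots, by the usual argument for
twisted Coxeter elements, which we repeat. Suppose that $wy=y$, with $y$ in the
span of the relative roots. Then $\theta y=y$ by \eqref{eq.remark}, so
$\sigma_1\cdots\sigma_ly=y$. Thus $y$ is orthogonal to the $\bar\alpha_i$ and to
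their $\theta$-translates, and $y=0$. Consequently each $w$-orbit of non-divisible
roots has sum zero. It therefore contains a positive root made negative by
$w^{-1}$, and such roots are exactly the $\sigma_1\cdots\sigma_{i-1}\bar\alpha_i$.

Now $K'$ is generated by $T_0'$ and its intersections with the root groups
\cite[5.2]{bt84}. Hence $\mathcal M$ contains $K'w=K'\theta$. The congruence on $m$
follows by projecting to $\mathbb Z/d\mathbb Z$.
\end{proof}

\subsection{A filtration}\label{sub.filt}
Let $R$ be a polynomial ring over $k$ in finitely many variables, to which
positive rational degrees have been assigned. In mixed characteristic we replace
$R$ by its perfection, with $\deg f^{1/p}=(\deg f)/p$. We write $f^{\langle q\rangle}$
for the part of $f$ of degree $q$, and set $\deg 0=-\infty$.

Let $\pi_E$ be a uniformizer of $E$. Put $\mathcal O_E(R)=R[[\pi_E]]$ in equal
characteristic, and $\mathcal O_E(R)=W(R)\otimes_{W(k)}\mathcal O_E$ in mixed
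characteristic. Each element has a unique expansion $f=\sum_{j\ge0}[f_j]\pi_E^j$,
where the brackets denote Teichm\"uller representatives in mixed characteristic
and can be ignored otherwise. We call the $f_j$ the \emph{digits} of $f$.

For $q\in\mathbb Q$, let $A_q$ be the set of $f$ such that $\deg f_j\le q+j/e$ for
all $j$. The \emph{initial form} of $f\in A_q$ is
\[
\ini_q(f)=\sum_j f_j^{\langle q+j/e\rangle}\tau^{j/e}\in R[[\tau^{1/e}]].
\]
If $q'<q$, then $A_{q'}\subset A_q$ and $\ini_q(A_{q'})=0$. A non-zero constant
$a\in\mathcal O_E$ lies in $A_{-v(a)}$, and its initial form there is a non-zero
multiple of $\tau^{v(a)}$.

\begin{lemma}\label{lem.filt}
The set $A_q$ is stable under convergent sums, and $\ini_q$ is additive for such
sums. Moreover $A_qA_{q'}\subset A_{q+q'}$, and
$\ini_{q+q'}(ff')=\ini_q(f)\ini_{q'}(f')$.
\end{lemma}
\begin{proof}
Since $[a][b]=[ab]$, it is enough to treat a convergent sum of terms $[a]\pi_E^j$
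with $\deg a\le q+j/e$. We must show that the $j$-th digit of the sum equals the
sum of the $a$'s in position $j$, modulo terms of degree less than $q+j/e$. In
equal characteristic this is obvious. In mixed characteristic
\[
[a]+[b]=[a+b]+\sum_{i\ge1}[P_i(a,b)]p^i,
\]
where $P_i^{p^i}$ is a homogeneous polynomial of degree $p^i$. Also, $p^i$ has
constant digits and positive valuation. So a carry has degree at most that of the
terms producing it, and it lands in a later position. There its degree is strictly
below the permitted bound. The claim follows by induction on $j$.
\end{proof}

We also record a standard fact about leading forms.

\begin{lemma}\label{lem.dim}
Let $g_1,\dots,g_N\in R$ satisfy $\deg g_i\le q_i$, where $q_i>0$. Let $Z$ be their
common zero set, and let $Z_\infty$ be that of the $g_i^{\langle q_i\rangle}$. Then
$\dim Z\le\dim Z_\infty$. If $Z_\infty=\{0\}$, the map $(g_1,\dots,g_N)$ is closed and
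has finite fibers.
\end{lemma}
\begin{proof}
After raising the $g_i$ to a $p$-th power often enough, we may assume that $R$ is a
polynomial ring. The graded ring associated to the degree filtration on $R/(g_i)$
has the same dimension as $R/(g_i)$, and it is a quotient of
$R/(g_i^{\langle q_i\rangle})$. This gives the inequality. If $Z_\infty=\{0\}$, finitely
many homogeneous elements generate $R$ as a module over
$k[g_i^{\langle q_i\rangle}]$. By induction on the degree, they also generate it over
$k[g_i]$.
\end{proof}

\subsection{Coordinates on the root groups}\label{sub.coord}
Let $\rho^\vee$ be half the sum of the positive coroots. It is an invariant
combination of the simple coroots with positive coefficients. So there are positive
rational numbers $h_i$ such that, if we put
\[
\eta_i=h_i\sum_{\alpha\in O_i}\alpha^\vee,\qquad \eta=\eta_1+\dots+\eta_l,
\]
then the average of $\eta$ under $\theta$ is $\rho^\vee$. The $\eta_i$ are fixed by
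$\Gamma$, and $\sigma_i\eta_i=-\eta_i$. For $\alpha\in O_i$, the number
$\langle\alpha,\eta_i\rangle$ is $2h_i$ in Case I and $h_i$ in Case II.

Fix $i$ and a uniformizer $\pi_i$ of $L_i$. We parametrize $U_i(F)\cap K'$ by
sequences $y=(y_0,y_1,\dots)$ in $k$. In Case I we write
\[
t=t_0\sum_r[y_r]\pi_i^r .
\]

In Case II we follow \cite[4.3]{bt84}. Choose $\zeta\in L_i$ with
$\zeta+\bar\zeta=1$ and $v(\zeta)$ as large as possible. Note that $v(\zeta)\le0$.
Then $t=\zeta s\bar s+t'$, where $t'$ lies in the $L_i'$-line defined by
$t'+\bar t'=0$. No element of this line has the same valuation as $\zeta$; otherwise,
the residue fields being equal, we could increase $v(\zeta)$ by subtracting one.
Hence the integers $f_iv(\zeta s\bar s)$ and $f_iv(t')$ have opposite parity, and
$v(t)$ is the smaller of $v(\zeta s\bar s)$ and $v(t')$. It follows that there are
$\iota\in\{0,1\}$ and $s_1,t_1\in L_i$, with
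\[
t_1+\bar t_1=0,\qquad v(\zeta s_1\bar s_1)=\delta+\iota/f_i,\qquad
v(t_1)=\delta+(1-\iota)/f_i,
\]
such that $U_i(F)\cap K'$ is parametrized by
\[
s=s_1\sum_r[y_{2r+\iota}]\pi_i^r,\qquad
t'=t_1\sum_r[y_{2r+1-\iota}](\pi_i\bar\pi_i)^r .
\]

We have thus identified $U_i(F)\cap K'$ with $\mathcal O_{L_i}$ or with
$\mathcal O_{L_i}\times\mathcal O_{L_i'}$, that is, with the $\mathcal O$-points of an
affine space $\mathcal U_i$. By the extension principle, the inclusion in $K'$ comes
from a morphism $\mathcal U_i\to\mathcal G$.

Now fix the level $n$. The $y_r$ that are visible modulo $\pi^n$ form a coordinate
system on $(\mathcal U_i)_n$, up to perfection in mixed characteristic. They include
all $y_r$ with $r<nf_i$. We treat them as variables of $R$ and set the remaining
$y_r$ equal to $0$. We assign degrees as follows:
\[
\deg y_r=
\begin{cases}
\tfrac12(h_i+r/f_i)&\text{if we are in Case II and $y_r$ occurs in $s$,}\\
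h_i+r/f_i&\text{otherwise.}
\end{cases}
\]
For a $k$-point $y$, let $\ord(y)$ be the least $r$ with $y_r\ne0$, or $\infty$ if
there is none.

\begin{lemma}\label{lem.coord}\hfill
\begin{enumerate}
\item The integral root coordinate of $u$ belonging to a root $\alpha$ of $T$ in
$U_i$ lies in $A_{\langle\alpha,\eta_i\rangle/2}$.
\item Every conjugate of $t/t_0$ lies in $A_{h_i}$. Its initial form, evaluated at a
$k$-point $y$, vanishes to order exactly $\ord(y)/f_i$ in $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
A conjugate of one of our series is obtained by conjugating its constants, and
leaving the $[y_r]$ alone. We use Lemma \ref{lem.filt} throughout.

In Case I, a conjugate of $t/t_0$ lies in $A_{h_i}$ and has initial form
$\sum_r\kappa_ry_r\tau^{r/f_i}$ with $\kappa_r\in k^\times$. Both assertions follow.

In Case II, a conjugate of $s/s_1$ lies in $A_{(h_i+\iota/f_i)/2}$ and has initial
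form $\sum_r\kappa_ry_{2r+\iota}\tau^{r/f_i}$ with $\kappa_r\in k^\times$. Since
$v(\zeta)\le0$, we have $v(s_1)-\delta/2\ge\iota/(2f_i)$. So the integral root
coordinates coming from $s$ lie in $A_{h_i/2}$.

It also follows that a conjugate of $\zeta s\bar s/t_0$ lies in $A_{h_i}$. At $y$, its
initial form has order $r/f_i$, where $r$ is the least index congruent to $\iota$
modulo $2$ with $y_r\ne0$. In the same way a conjugate of $t'/t_0$ lies in $A_{h_i}$,
and its initial form has order $r'/f_i$, where $r'$ is the least index of the other
parity with $y_{r'}\ne0$. As $r$ and $r'$ differ unless both are infinite, there is
no cancellation in the sum. This proves (2) and the rest of (1).
\end{proof}

\subsection{The initial form of a trace}\label{sub.trace}
Fix $z_0\in T_0'$ and $m\ge1$ with $m\equiv1\pmod d$. Put
$\mathcal U=(\mathcal U_1\times\dots\times\mathcal U_l)^m$, and define
$\Pi:\mathcal U\to\mathcal G$ by
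\[
\Pi(u^{(1)},\dots,u^{(m)})\,\theta=z_0\,\epsilon(u^{(1)})\cdots\epsilon(u^{(m)}).
\]
Let $y_i^{(b)}$ be the sequence of coordinates of $u_i^{(b)}$, with the degrees just
assigned, and let $R$ be generated by all of them. Then $c_j\Pi$ defines an element
of $\mathcal O_E(R)$.

\begin{proposition}\label{prop.ini}
Put $D_j=mh_jf_j/e_j$. Then $c_j\Pi\in A_{D_j}$. Its initial form, evaluated at a
$k$-point, vanishes to order exactly
\[
\frac1{e_j}\sum_{b=1}^m\ord\bigl(y_j^{(b)}\bigr).
\]
\end{proposition}
\begin{proof}
Write $V=V_j$ and $\lambda=\lambda_j$. Let $V(\beta)$ be the space of relative weight
$\lambda-\beta$. Here $\beta$ is a non-negative integral combination of simple
relative roots, and $V(0)$ is the highest weight line. Choose a basis of
$\Lambda_j$ adapted to this decomposition. The operators $zz_0$, $\dot\sigma_i$ and
$\theta$ have constant integral entries, which lie in $A_0$. The first preserves each
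$V(\beta)$, and the last maps $V(\beta)$ to $V(\theta\beta)$.

The divided powers of the root vectors preserve $\Lambda_j$. Hence, by Lemma
\ref{lem.coord}(1), an entry of $u_i\dot\sigma_i$ leading from relative weight $\xi$
to relative weight $\xi'$ vanishes unless $\xi'-\xi\in\mathbb Z\bar\alpha_i$, and it
lies in $A_q$ with
\begin{equation}\label{eq.step}
q=\tfrac12\langle\xi'-\sigma_i\xi,\eta_i\rangle
=\tfrac12\langle\xi+\xi',\eta_i\rangle .
\end{equation}

Expand the trace of $zz_0\epsilon(u^{(1)})\cdots\epsilon(u^{(m)})$ as a sum of
products of matrix entries. Consider a non-zero term. Say that it uses an entry of
$u_i^{(b)}\dot\sigma_i$ whose row belongs to $V(\beta_{i-1}^{(b)})$ and whose column
belongs to $V(\beta_i^{(b)})$. Then
\[
\gamma_i^{(b)}:=\beta_i^{(b)}-\beta_{i-1}^{(b)}\in\mathbb Z\bar\alpha_i,
\qquad \beta_l^{(b)}=\theta\beta_0^{(b+1)},
\]
with $b$ read modulo $m$. By \eqref{eq.step}, the term lies in
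$A_{m\langle\lambda,\eta\rangle-D}$, where
\begin{align*}
D&=\sum_{b,i}\tfrac12\bigl\langle\beta_{i-1}^{(b)}+\beta_i^{(b)},\eta_i\bigr\rangle\\
&=\Bigl\langle\sum_b\beta_0^{(b)},\eta\Bigr\rangle
+\sum_i\Bigl\langle\sum_b\gamma_i^{(b)},\,
\tfrac12\eta_i+\sum_{i'>i}\eta_{i'}\Bigr\rangle .
\end{align*}

Put $\beta=\sum_b\beta_0^{(b)}$. Then
$\theta\beta-\beta=\sum_i\sum_b\gamma_i^{(b)}$. By \eqref{eq.remark} we have
$\theta\beta=\beta$, and so $\sum_b\gamma_i^{(b)}=0$ for each $i$. Therefore
\[
D=\langle\beta,\eta\rangle=\langle\beta,\rho^\vee\rangle .
\]
This is positive unless all $\beta_0^{(b)}$ vanish. In that case all $\beta_l^{(b)}$
vanish. So do all $\gamma_i^{(b)}$, the $\bar\alpha_i$ being linearly independent, and
hence all $\beta_i^{(b)}$.

Now $m\langle\lambda,\eta\rangle=mh_j|\Omega_j\cap O_j|=D_j$. We conclude that
$c_j\Pi\in A_{D_j}$, and that its initial form is that of the single term that stays
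on the highest weight line. By Lemma \ref{lem.top}, this term is a constant unit
times a product over $b$, whose $b$-th factor consists of $f_j/e_j$ conjugates of the
parameter $t/t_0$ of $u_j^{(b)}$. Lemma \ref{lem.coord}(2) now gives the order of
vanishing.
\end{proof}

\subsection{End of the proof}
Let $a\in\mathbb A(\mathcal O)$, and let $Z\subset\mathcal G_n$ be the fiber of $c_n$
over the image of $a$. The set $\Pi_n^{-1}(Z)\subset\mathcal U_n$ is defined by the
vanishing of the first $ne$ digits of each $c_j\Pi-a_j$. Since $a_j\in A_0$ and
$D_j>0$, subtracting $a_j$ does not change the initial form. By Proposition
\ref{prop.ini}, the set $Z_\infty$ that Lemma \ref{lem.dim} attaches to these
equations is given by
\begin{equation}\label{eq.mono}
\sum_{b=1}^m\ord\bigl(y_j^{(b)}\bigr)\ge ne_j\qquad(j=1,\dots,l).
\end{equation}
Since $ne_j\le nf_j$, this is a finite union of coordinate subspaces, each of
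codimension $n\sum_je_j=\dim\mathbb A_n$. Therefore $\Pi_n^{-1}(Z)$ has codimension at
least $\dim\mathbb A_n$ in $\mathcal U_n$.

Let $Z_0$ be an irreducible component of $Z$. By Lemma \ref{lem.gen}, we can choose
$z_0$ and $m$ so that $\Pi_n^{-1}(Z_0)$ is non-empty. Because $\mathcal G_n$ is smooth,
the codimension of $\Pi_n^{-1}(Z_0)$ in $\mathcal U_n$ is at most that of $Z_0$ in
$\mathcal G_n$. So $Z_0$ has codimension at least $\dim\mathbb A_n$. Thus $c_n$ is a
morphism of smooth varieties whose non-empty fibers all have dimension
$\dim\mathcal G_n-\dim\mathbb A_n$. Such a morphism is flat
\cite[Theorem 23.1]{matsumura}.

For surjectivity, take $m=1$ and $z_0=1$. Restrict $c_n\Pi_n$ to the coordinate
subspace $Y$ on which only the first $ne_j$ coordinates of each $y_j^{(1)}$ may be
non-zero. On $Y$ the conditions \eqref{eq.mono} hold only at the origin. By Lemma
\ref{lem.dim}, the map from $Y$ given by the first $ne$ digits of the $c_j\Pi$ is
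closed and has finite fibers. These digits separate the points of $\mathbb A_n$, so the
image of $Y$ in $\mathbb A_n$ is closed and has dimension $\dim Y=\dim\mathbb A_n$. As
$\mathbb A_n$ is irreducible, $c_n$ is surjective. This completes the proof of Theorem
\ref{thm.flat}.

\section{Proofs of Theorem \ref{thm.strata} and Corollary \ref{cor.gl}}
\subsection{Proof of Theorem \ref{thm.strata}}\label{sub.strata}
Let $\mathcal T$ be the connected N\'eron model of $T$. We suppress the map $G'\to G$
from the notation. The open cell of the parahoric group scheme \cite[4.6]{bt84} shows
that $K=\mathcal T(\mathcal O)K'$, and that the same relation holds between the $n$-th
congruence subgroups.

Put $P=\mathcal G\times\mathcal T\times\mathcal G$, and define
\[
\psi:P(\mathcal O)\to X,\qquad \psi(g_1,t,g_2)=g_1\,zt\,g_2\,\theta(g_1)^{-1}.
\]
After the change of variable $g_2\mapsto\theta(g_1)g_2^{-1}$, this is an orbit map for
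the transitive action of $(K'\rtimes\mathcal T(\mathcal O))\times K'$ on $X$. So for $n'$
large compared to $n$, it induces a map $P_{n'}\to X/K(n)$ that is surjective and open,
with fibers of constant pure dimension. Constructibility, closures and codimensions of
right $K(n)$-invariant subsets of $X$ can therefore be determined after pulling back by
$\psi$.

Write $c^{t}$ for the map $c$ formed with $zt$ in place of $z$; note that
$\nu_{zt}=\mu$. By the extension principle, $(g_1,t,g_2)\mapsto c^{t}(g_2)$ is a
morphism $C:P\to\mathbb A$. Applying Theorem \ref{thm.flat} for each $t$, we see that
$C_n$ is surjective and that its fibers have codimension $\dim\mathbb A_n$. Hence $C_n$
is faithfully flat.

The Newton point of $\psi(g_1,t,g_2)$ is that of $ztg_2$. By Proposition
\ref{prop.base}, it lies in $\mathcal N_\mu$, and for $\nu\in\mathcal N_\mu$ we have
\[
\psi^{-1}(X_\nu)=C^{-1}(\mathbb A_\nu),\qquad
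\psi^{-1}(X_{\le\nu})=C^{-1}(\mathbb A_{\le\nu}).
\]
Multiplying $\psi(g_1,t,g_2)$ on the right by an element of $K(n)$ amounts to changing
$t$ and $g_2$ within their classes modulo $\pi^n$. So $X_\nu$ and $X_{\le\nu}$ are right
$K(n)$-invariant for large $n$. Parts (1), (2) and (3) now follow from Proposition
\ref{prop.base}(2) and the faithful flatness of the maps $C_n$.

When $G=G'$, we may omit the factor $\mathcal T$. The composition of $\psi$ with the map
in (4) is then $(g_1,g_2)\mapsto c(g_2)$. The same argument applies to the inverse image
of any cylinder, and this proves (4).

\subsection{Proof of Corollary \ref{cor.gl}}\label{sub.gl}
The elements of $GL_N(\mathcal O)$ with a given determinant form a coset
$zSL_N(\mathcal O)$, with $z$ diagonal and $\nu_z=0$. The remaining coefficients of the
characteristic polynomial of $zg$ are fixed unit multiples of
$c_1(g),\dots,c_{N-1}(g)$. By Theorem \ref{thm.flat}, the fibers of the truncated
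characteristic polynomial on $(GL_N)_n$ therefore have codimension $nN$.

Any point of $(\mathfrak{gl}_N)_n$ can be moved into the open subset $(GL_N)_n$ by adding
a scalar matrix, and this operation permutes the fibers. So all fibers have codimension
$nN$, and the map is flat. For the last assertion we may assume that the ground field is
algebraically closed. We then take $\mathcal O=k[[\pi]]$ and $n=m+1$, and consider the
fiber containing $0$.

\end{document}
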